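\documentclass[a4paper,12pt]{amsproc}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rk}{Remark}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\PP}{\mathbf P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\hdeg}{\widehat{\deg}\,}

\begin{document}

\title{ON THE RATIONAL APPROXIMATION OF DIFFERENTIALLY ALGEBRAIC SERIES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f\in\C[[x]]$ be a solution of an algebraic differential equation, of any
order and not necessarily linear, and suppose that $f$ is not rational. We
prove that $\ord(Qf-P)\leq(1+\varepsilon)(\deg P+\deg Q)+C(f,\varepsilon)$
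for all nonzero polynomials $P$ and $Q$. Thus $f$ has approximation exponent
$2$, which settles for power series a problem raised by Kolchin in 1959.
A sequence of better approximants is excluded by means of an auxiliary
differential polynomial. When the approximants have no differential equation
in common, a count of dimensions provides it. Otherwise they are leaves of a
foliation. Using Vojta's height inequality, recently proved by OpenAI, we show
that $f$ then depends rationally on its initial conditions, and the auxiliary
polynomial is extracted from a Wronskian. As an application, the ratio of two
consecutive exponents in a differentially algebraic series tends to $1$.
\end{abstract}

\maketitle

\section{Introduction}

Consider a power series $f\in\C[[x]]$ that is not a rational function, and
write $\ord$ for the order of vanishing at $x=0$. By linear algebra, there are
polynomials $P,Q$ of degrees at most $a,b$, not both zero, such that
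$\ord(Qf-P)>a+b$. For an arbitrary series this multiplicity can be far larger.
Suppose however that $f$ is \textit{differentially algebraic}, that is,
$G(x,f,f',\ldots,f^{(r)})=0$ for a nonzero polynomial $G$. After earlier work
of E.~Maillet, E.~Kolchin proved in \cite{Ko} an analogue of Liouville's
theorem: $\ord(f-P/Q)$ is at most $\lambda\max(\deg P,\deg Q)+O(1)$, with an
exponent $\lambda$ that depends on the equation. He asked for an improvement
like the one made by Thue, Siegel and Roth for algebraic numbers.

For \textit{linear} equations, the exponent $2+\varepsilon$ was obtained by
D.~and G.~Chudnovsky \cite{CC} and by C.~Osgood \cite{Os}. We refer to
\cite[Section 3.2]{CDT} for an account of the problem and of its arithmetic
applications. These proofs take Wronskians of monomials in the solutions, and
they use that the monomials of a given degree span a space stable under
derivation. This fails for a nonlinear equation, where derivation raises the
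degree. To our knowledge the nonlinear problem has remained open.

The case $Q=1$ concerns gaps. If an infinite series $\sum a_jx^{n_j}$, with
$a_j\neq0$, is differentially algebraic, the ratios $n_{j+1}/n_j$ are bounded
by the above. L.~Lipshitz and L.~Rubel \cite{LR} excluded Hadamard gaps, that
is $\liminf n_{j+1}/n_j>1$. This leaves room for infinitely many long gaps
separated by dense blocks.

We show that every differentially algebraic series that is not rational
satisfies
$$\ord(Qf-P)\leq(1+\varepsilon)(\deg P+\deg Q)+O(1).$$
This gives Roth's exponent, and also $n_{j+1}/n_j\rightarrow1$. The proof
relies on Vojta's height inequality over number fields, which we quote from
the recent preprint \cite{OAI}. The difficulty is that such an inequality has
an exceptional set, and that the approximants may well lie in it: for example,
all the Pad\'e approximants of $e^x$ satisfy one algebraic differential
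equation. Most of the paper deals with this situation. We show that it forces
the Taylor expansion $f(x+t)$ to depend rationally on the initial conditions,
and that this property can replace linearity in the Wronskian method.

\section{Preliminary observations}

The following inequality was conjectured by P.~Vojta
\cite[Conjecture 2.3]{Vo} and is proved in \cite[Theorem A]{OAI}. Heights are
absolute and logarithmic, $N_S^{(1)}$ is the truncated counting function, and
$\operatorname{disc}(p)$ is the logarithmic root discriminant of the field of
definition of $p$.

\begin{thm}\label{vojta}
Let $X$ be a smooth projective variety over a number field, $D$ a divisor with
simple normal crossings, $L$ an ample divisor, and $S$ a finite set of places
containing the infinite ones. Given $r\geq1$ and $\varepsilon>0$, there are a
proper closed subset $Z\supseteq D$ and a constant $C$ such that
$$h_{K_X+D}(p)\leq N_S^{(1)}(D,p)+\operatorname{disc}(p)+\varepsilon h_L(p)+C$$
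for all algebraic points $p\notin Z$ of degree at most $r$.
\end{thm}

We shall apply it to a sequence of rational functions, viewed as a single
element of an ultrapower, as in the theory of globally valued fields
\cite{BDHS}. Fix a finitely generated field $E\subseteq\C$, put $k=E(x)$, and
fix positive integers $h_n\rightarrow\infty$. Limits in $n$, and the words
``almost all $n$'', refer to a fixed nonprincipal ultrafilter. Let $\cP$ be
the field of complex Puiseux series and $\cL$ its ultrapower. The field $\cL$
is algebraically closed, contains $\cP$, and carries the derivation
$\partial=d/dx$. For $g=(g_n)\in\cL$ set
$$v(g)=\lim\frac{\ord g_n}{h_n}\in[-\infty,+\infty].$$
Then $\cO=\{v\geq0\}$ is a valuation ring with maximal ideal $\fm=\{v>0\}$,
and $\partial g/g\in\cO$ for every $g\neq0$. The residue field
$\kappa=\cO/\fm$ is a differential extension of $\cP$, and
$L(g)=g\cO/g\fm$ is a differential module of rank one over $\kappa$.

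\begin{lem}\label{res}
If $L(g)$ comes by extension of scalars from a differential module over $\cP$,
then $v(g)=0$. If $L(g)\simeq L(g')$, then $v(g/g')=0$.
\end{lem}

\begin{proof}
In the first case $\partial(ug)/(ug)-a\in\fm$ for some $u\in\cO^*$ and
$a\in\cP$. Comparing the coefficients of $1/x$, we see that $\ord(u_ng_n)$
equals the residue of $a$ for almost all $n$. Hence $v(g)=0$. In the second
case $L(g/g')$ is trivial.
\end{proof}

Until the end of Section 3.1, we fix $y=(y_n)\in\cO$ with $y_n\in k$ and
$\deg y_n=O(h_n)$, and we assume that $y$ is differentially algebraic over
$k$. The field $K=k(y,\partial y,\ldots)$ is then finitely generated over $k$,
say of transcendence degree $d$. Its elements are sequences in $k$ of degree
$O(h_n)$, so $v$ is a real valuation on $K$, trivial on $k$. Since $K$ lies in
an ultrapower of $k$, the extension $K/k$ is regular. The derivation acts on
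$\Omega=\Omega_{K/k}$ by $\partial(a\,db)=\partial a\,db+a\,d\partial b$.

\begin{lem}\label{indep}
Let $f\in E[[x]]$ be differentially algebraic over $k$, and let
$F=k(f,f',\ldots)$. Let $K_0$ be a differential field between $k$ and $K$ on
which $v$ is trivial. Then $K_0$ and $F$ are linearly disjoint over $k$ in
$\kappa$.
\end{lem}

\begin{proof}
The map $K_0\otimes_kF\rightarrow\cO$ is injective, as one checks for each
index $n$. Let $\mathcal S\subseteq\cO$ be the localization of $K_0\otimes_kF$
at the preimage of $\fm$. It is a noetherian local ring, stable under
$\partial$. We have to show that its maximal ideal $\fp$ is zero.

Otherwise $\fp\cO=g\cO$ with $g\neq0$ and $v(g)>0$, and $L(g)$ is a quotient
of the differential module $\fp/\fp^2\otimes\kappa$. In characteristic zero
the conormal map
$$\fp/\fp^2\otimes\kappa\longrightarrow
\Omega_{\mathcal S/K_0}\otimes\kappa=\Omega_{F/k}\otimes_F\kappa$$
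is injective, and it commutes with $\partial$. Now $\Omega_{F/k}\otimes_F\cP$,
like every differential module over $\cP$, has a composition series with
factors of rank one \cite[Chapter 3]{PS}. So $L(g)$ comes from $\cP$, which
contradicts Lemma \ref{res}.
\end{proof}

We now introduce heights. Let $Y$ be a normal projective model over $k$ of a
subfield of $K$, and $D$ a Cartier divisor on $Y$. Write
$\cO_Y(-D)=(g_i)(g'_j)^{-1}$, where the nonzero rational functions $g_i$, and
likewise the $g'_j$, generate an invertible fractional ideal. For a valuation
$w$ trivial on $k$, the number $w(D)=\min w(g_i)-\min w(g'_j)$ is the value of
a local equation of $D$ at the centre of $w$. For $a\in\PP^1(\C)$ put
$$\lambda_{a,n}(D)=\min_i\ord_ag_{i,n}-\min_j\ord_ag'_{j,n}.$$
These are the usual local heights. Another choice of the $g_i,g'_j$ changes
them only for $a$ in a fixed finite set, and by a bounded amount. Define
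$$\alpha(D)=\lim\frac1{h_n}\sum_a\lambda_{a,n}(D),\qquad
\beta(D)=\lim\frac1{h_n}\sum_{a\neq0}\lambda_{a,n}(D)=\alpha(D)-v(D).$$
Both are additive and compatible with pull-back, and $\alpha$ vanishes on
principal divisors. For $D$ effective, put
$$\beta_1(D)=\lim\frac1{h_n}\#\{a:\lambda_{a,n}(D)>0\}.$$
This is an increasing function of the support of $D$, and
$0\leq\beta_1(D)\leq\beta(D)$.

Call a valuation of $K/k$ \textit{stable} if its ring is stable under
$\partial$.

\begin{lem}\label{stable}
Let $D$ be a Cartier divisor on a model of $K$. If $w(D)\geq0$ for every
stable valuation $w$, then $\beta(D)\geq0$.
\end{lem}

\begin{proof}
For fixed $a$, the valuation $g\mapsto\lim(\ord_ag_n)/h_n$ is stable, so
$\lim\lambda_{a,n}(D)/h_n\geq0$. Suppose $\beta(D)<0$. Then, given any finite
set, for almost all $n$ there is a point $a$ outside it with
$\lambda_{a,n}(D)<0$. Enumerate the points of $\PP^1(\overline E)$, and let
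$a_n$ be the last one with $\lambda_{a_n,n}(D)<0$. The sequence $a_n$ leaves
every finite set. So $g\mapsto(\ord_{a_n}g_n)$, with values in the ultrapower
of $\mathbf Z$, is a valuation trivial on $k$. It is stable, and negative on
$D$, a contradiction.
\end{proof}

For a nonzero $\omega\in\bigwedge^q\Omega$ and a smooth projective model $Y$
of $K$, let $\dv_Y\omega$ be the divisor of $\omega$ as a rational section of
$\bigwedge^q\Omega_Y$. The next lemma is our only use of Theorem \ref{vojta}.
Its first step is a function field form of that theorem (compare \cite{Pe}).

\begin{lem}\label{height}
Let $\xi_1,\ldots,\xi_q\in K$ be algebraically independent over $k$, and let
$\omega=\frac{d\xi_1}{\xi_1}\wedge\ldots\wedge\frac{d\xi_q}{\xi_q}$. Let $Y$
range over the smooth projective models of $K$, and let $Y_0$ be one of them.

\textup{(a)} One has $\beta(\dv_Y\omega)\leq0$.

\textup{(b)} If $v$ is nontrivial on $k(\xi)$, there is $c>0$ such that
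$\beta(\dv_Y\omega)+v(\dv_{Y_0}\omega)\leq-c$ for all $Y$.
\end{lem}

\begin{proof}
Let $B$ be a smooth projective model of $k(\xi)$, and $\Delta$ a divisor with
simple normal crossings on $B$. We first prove
\begin{equation}\label{ff}
\alpha(K_B+\Delta)\leq\beta_1(\Delta).
\end{equation}
Let $T$ be a projective variety over a number field, with function field $E$.
Its closed points of degree at most $r$ are dense, for some $r$. Realize
$(B,\Delta)$ as the generic fibre of a morphism $(X,D)\rightarrow
T\times\PP^1$, with $(X,D)$ as in Theorem \ref{vojta}. Fix $L$ and
$\varepsilon$. The $n$-th terms of the $\xi_i$ give a rational section of this
morphism. For almost all $n$ it is not contained in $Z$, because the $\xi_i$
are algebraically independent.

Restrict this section to $\{s\}\times\PP^1$, for a general closed point $s$ of
degree at most $r$. We get a curve $\sigma:\PP^1\rightarrow X$ defined over a
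number field. Up to terms bounded independently of $n$, the degree of
$\sigma^*(K_X+D)$ is $\sum_a\lambda_{a,n}(K_B+\Delta)$, and the number $m$ of
geometric points of $\sigma^{-1}(D)$ is $\#\{a:\lambda_{a,n}(\Delta)>0\}$.
Apply Theorem \ref{vojta} to $\sigma(x)$, for integers $x\rightarrow\infty$.
The discriminant stays bounded, and $N_S^{(1)}\leq m\log x+O(1)$. Dividing by
$\log x$, we find $\deg\sigma^*(K_X+D)\leq m+\varepsilon\deg\sigma^*L$. Divide
by $h_n$, take the limit, and let $\varepsilon\rightarrow0$. This gives
\eqref{ff}.

Say that $(B,\Delta)$ is \textit{adapted} to $Y$ if $\Delta$ contains the
zeros and poles of the $\xi_i$, and if there are a normal projective $Y'$, a
birational morphism $\rho:Y'\rightarrow Y$ and an equidimensional morphism
$\pi:Y'\rightarrow B$ inducing $k(\xi)\subseteq K$, with $\pi$ smooth at the
generic point of each prime divisor not lying over $\Delta$. Adapted pairs
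exist, by flattening \cite{RG}, generic smoothness and resolution of the base.
We may require that $B$ dominate a given model, and that $\Delta$ contain the
preimage of a given proper closed subset. Put
$$\Gamma=\pi^*(\dv_B\omega+\Delta)-\rho^*\dv_Y\omega .$$
Along a prime divisor of $Y'$, the order of $\omega$ is at least that of
$\rho^*\dv_Y\omega$. If the divisor is not over $\Delta$, this order equals
that of $\pi^*\dv_B\omega$. If it is over $\Delta$, it dominates a component
$\{b_1=0\}$. The local generator $\frac{db_1}{b_1}\wedge db_2\wedge\ldots\wedge
db_q$ of $K_B+\Delta$ then pulls back to a form with a simple pole, since
$b_2,\ldots,b_q$ stay algebraically independent on the divisor. Hence $\Gamma$
is effective and its support contains $\pi^{-1}(\Delta)$. Therefore
$\beta(\Gamma)\geq\beta_1(\Delta)$, and \eqref{ff} yields
\begin{equation}\label{adapt}
\beta(\dv_Y\omega)=\alpha(K_B+\Delta)-v(\dv_B\omega+\Delta)-\beta(\Gamma)
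\leq-v(\dv_B\omega+\Delta).
\end{equation}
The divisor $\dv_B\omega+\Delta$ is effective, so (a) follows.

For (b), take $(B_0,\Delta_0)$ adapted to $Y_0$, with $\Delta_0$ containing
the centre of $v$. The corresponding divisor $\Gamma_0$ satisfies
$c=v(\Gamma_0)>0$. Take $(B,\Delta)$ adapted to $Y$, dominating $B_0$, with
$\Delta$ containing the preimage of $\Delta_0$. Logarithmic forms pull back to
logarithmic forms, so
$$v(\dv_B\omega+\Delta)\geq v(\dv_{B_0}\omega+\Delta_0)
=v(\dv_{Y_0}\omega)+c.$$
We conclude by \eqref{adapt}.
\end{proof}

Our last observation is that $\partial$ can be made regular at the centre of
$v$. The third step of the proof adapts Kaplansky's treatment of pseudo-limits
\cite{Ka} and the Newton polygon argument of Grigoriev and Singer \cite{GS}.

\begin{lem}\label{model}
There is a smooth projective model $Y_0$ of $K$ whose local ring $\mathcal R$
at the centre of $v$ is stable under $\partial$.
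\end{lem}

\begin{proof}
\textit{Step 1.} Let $\overline K\subseteq\cL$ be the algebraic closure of
$K$, and let $\omega_0$ generate the canonical sheaf at the centre of $v$ on
some smooth projective model $Y$. We claim that, for every transcendence basis
$\xi_1,\ldots,\xi_d$ of $\overline K/k$,
\begin{equation}\label{bounded}
v\Big(\frac{d\xi_1}{\xi_1}\wedge\ldots\wedge\frac{d\xi_d}{\xi_d}\Big/\omega_0
\Big)\geq\alpha(K_Y).
\end{equation}
For $\xi_i\in K$ this is Lemma \ref{height}(a), as $v=\alpha-\beta$. It
remains to see that $d\xi/\xi$, for $\xi\in\overline K^*$, is a combination
with coefficients in $\cO$ of forms $dg/g$ with $g\in K^*$. This holds in a
totally ramified extension obtained by extracting roots, where monomials in
the roots form a valuation basis. It holds in an unramified extension, where
the valuation ring is local-\'etale and the value group is unchanged. In
residue characteristic zero, every finite extension lies in a tower of these
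two kinds.

\textit{Step 2.} Consider elements $u_1,\ldots,u_m$ of $\overline K\cap\cO$
with residues algebraically independent over $k$, elements
$\zeta_1,\ldots,\zeta_r$ of $\overline K^*$ with values independent over $\Q$,
and $z\in\overline K\cap\cO$. Choose compatible roots of the $\zeta_i$. A
\textit{monomial} is a product $c_0\zeta^a$, where $a\in\Q^r$ and $c_0\neq0$
is algebraic over $k(u)$, so that $v(c_0)=0$. Let $A$ be the ring of finite
sums of monomials, and $A^+=A\cap\cO$. We call these data a \textit{chart} if
$y$, the $\partial u_i$ and the $\partial\zeta_i/\zeta_i$ lie in $A^+[z]$.
Then $\partial c/c\in A^+[z]$ for every monomial $c$.

One chart is $m=r=0$, $z=y$. Take a chart with $m+r$ maximal. We are going to
prove that $m+r=d$. Suppose $m+r<d$. Then $z$ is transcendental over $A$, for
otherwise the algebraic closure of $k(u,\zeta)$ would be a differential field
containing $y$.

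We get another chart on replacing $z$ by $z-\varphi$ with $\varphi\in A^+$, or
by $z/c$ for a monomial $c$ with $0\leq v(c)\leq v(z)$. If $v(z)$ were not the
value of a monomial, we could enlarge the chart with $\zeta_{r+1}=z$, taking
$\partial z/z$ as the new $z$. If $z$ were a unit with residue transcendental
over $k(u)$, we could enlarge it with $u_{m+1}=z$, taking $\partial z$ as the
new $z$. By maximality, each $z-\varphi$ thus has a monomial as leading term.
So, after subtracting a first term from $z$, there are monomials
$c_1,c_2,\ldots$ such that
$$v(z-\varphi_j)=v(c_j)=\gamma_j,\qquad\varphi_j=c_1+\ldots+c_{j-1},\qquad
0<\gamma_1<\gamma_2<\ldots$$
Complete $(u,\zeta,z)$ to a transcendence basis, and replace $z$ by
$z-\varphi_j$ in \eqref{bounded}. The form is multiplied by
$z/(z-\varphi_j)$. Hence the $\gamma_j$ have a finite limit $\gamma$.

\textit{Step 3.} Identify $A[z]$ with $A[X_0]$, and extend
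$\partial:A\rightarrow A[X_0]$ to a derivation $D$ of $A[X_0,X_1,\ldots]$ by
$DX_i=X_{i+1}$. Evaluation at the point $p=(z,\partial z,\ldots)$ carries $D$
to $\partial$. The polynomial $D^i\varphi_j$ involves only
$X_0,\ldots,X_{i-1}$ and has coefficients in $A\cap\fm$. So the triangular
system $D^i(X_0-\varphi_j)=0$, $i\geq0$, has a unique solution $p_j$, with
coordinates in $A^+$. The difference between $(p-p_j)_i$ and
$\partial^i(z-\varphi_j)$ is $(D^i\varphi_j)(p)-(D^i\varphi_j)(p_j)$. By
induction on $i$,
\begin{equation}\label{close}
v\big((p-p_j)_i\big)\geq\gamma_j,\qquad
v\big((p-p_j)_i-\partial^i(z-\varphi_j)\big)>\gamma_j.
\end{equation}

Take a nonzero $G\in A[X_0,\ldots,X_d]$ with $G(p)=0$. Let $b_l$ be the least
value of a coefficient of degree $l$ in the Taylor expansion of $G$ at $p$.
For $s<\gamma$ close to $\gamma$, the minimum of $b_l+ls$ is attained at a
single index $\mu$, independent of $s$, and $\mu\geq1$. Replacing $G$ by a
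suitable partial derivative of order $\mu-1$, which need not vanish at $p$, we
may assume $\mu=1$. For large $j$, the least value of the first partial
derivatives at $p_j$ is then also $b_1$. So $b_1$ is the value of a monomial,
and dividing by it we may assume $b_1=0$. Thus, for $j\geq j_0$,
\begin{equation}\label{newton}
b_1=0,\qquad b_l+l\gamma_j>\gamma_j\quad(l\neq1).
\end{equation}
The operator $\ell=\sum_i\frac{\partial G}{\partial X_i}(p)\,\partial^i$ has a
nonzero reduction $\bar\ell\in\kappa[\partial]$. By \eqref{close} and
\eqref{newton},
$$v\big(G(p_j)+\ell(z-\varphi_j)\big)>\gamma_j.$$
If $v(\ell(z-\varphi_j))>\gamma_j$, then $L(z-\varphi_j)$ is a quotient of the
finite-dimensional module $\kappa[\partial]/\kappa[\partial]\bar\ell$. By
Lemma \ref{res} this happens for finitely many $j$. Increasing $j_0$, we have
$v(G(p_j))=\gamma_j$ for all $j\geq j_0$.

Put $c=c_{j_0}$, $X_0^*=(X_0-\varphi_{j_0})/c$ and $X_i^*=D^iX_0^*$. The ring
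$A^+[X^*]$ is stable under $D$. From $X_i=D^i\varphi_{j_0}+D^i(cX_0^*)$ we get
by induction that $X_i-(p_{j_0})_i\in cA^+[X^*]$. By \eqref{close} and
\eqref{newton}, the coefficients of degree $l$ in the expansion of $G$ at
$p_{j_0}$ have value at least $(1-l)\gamma_{j_0}$. Hence $G/c\in A^+[X^*]$.

Write $G/c$, the $Du_i$ and the $D\zeta_i/\zeta_i$ as polynomials in $X^*$.
Let $M$ be the monoid generated by the finitely many values, all nonnegative,
of the monomials in their coefficients. Let $A_M$ be the ring of sums of
monomials with values in $M$. Then $A_M[X^*]$ is stable under $D$. The point
$p_j$ is defined by the equations $D^i(X_0^*-\psi_j)=0$, where
$\psi_j=(c_{j_0}+\ldots+c_{j-1})/c$. If $\psi_j\in A_M$, its coordinates
$X_i^*$ lie in $A_M$, and so does $G(p_j)/c$. Then
$\gamma_j-\gamma_{j_0}\in M$, so that $\psi_{j+1}\in A_M$. Since
$\psi_{j_0}=0$, all the numbers $\gamma_j-\gamma_{j_0}$, $j\geq j_0$, lie in
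$M$. But a bounded subset of $M$ is finite. This contradiction proves $m+r=d$.

\textit{Step 4.} Thus $v$ is an Abhyankar valuation of $K/k$. Choose anew $u$
and $\zeta$, now in $K$, with $m+r=d$ and $v(\zeta_i)>0$. By
\cite[Theorem 1.1]{KK}, $v$ dominates a smooth local ring $\mathcal R$ of $K$,
of dimension $r$, in which finitely many prescribed nonzero elements of
$K\cap\cO$ are units times monomials in regular parameters $a_1,\ldots,a_r$.
Prescribe the nonzero elements among $u_i,\zeta_i,\partial u_i,
\partial\zeta_i/\zeta_i$. The matrix of exponents of the $\zeta_i$ is
invertible over $\Q$, and the $u_i$ give a transcendence basis of the residue
field of $\mathcal R$ over $k$. So $dx$, the $du_i$ and the $d\zeta_i/\zeta_i$
form a basis of the module of forms on $\mathcal R/E$ with logarithmic poles
along $a_1\cdots a_r=0$. On this basis $\partial$ takes values in
$\mathcal R$. Hence $\partial\mathcal R\subseteq\mathcal R$. Compactify, and
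resolve the singularities, to obtain $Y_0$.
\end{proof}

\section{Multiplicity of the remainder}

\subsection{Approximants satisfying a differential equation}

Let $\tau:K\rightarrow K[[t]]$, $\tau(g)=\sum\partial^ig\,t^i/i!$, be the
Taylor homomorphism. Our aim is to find a differential subfield $K_0$, on which
$v$ is trivial, such that $\tau(y)$ lies in the compositum $K\cdot K_0((t))$.
The elements of $K_0$ will be the first integrals of a foliation of positive
slope. The construction follows Bogomolov and McQuillan \cite{BM} and Campana
and P\u aun \cite{CP}, with a degree that treats the point $x=0$ separately.

From now on, a model is a smooth projective model $\rho:Y\rightarrow Y_0$ over
the one of Lemma \ref{model}. For a divisor $D$ on $Y$, set
$$\deg D=\beta(D)+v(\rho_*D).$$
This is additive, invariant under pull-back, and zero on principal divisors.
Moreover,
\begin{equation}\label{positive}
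\deg D\geq0\quad\text{if }w(D)\geq0\text{ for every stable valuation }w.
\end{equation}
Indeed, the localizations of $\mathcal R$ at its primes of height one are
stable, so $\rho_*D$ is effective at the centre of $v$, and Lemma \ref{stable}
takes care of $\beta(D)$.

In particular $\deg$ is nonnegative on effective divisors. It therefore
depends only on numerical classes and, after averaging over Galois conjugates,
defines a movable curve class on $Y_{\bar k}$. We use the following theorem
\cite[Theorem 4.2]{GKP}: for such a class, the maximal slope $\mu_{\max}$ of
the reflexive tensor product of two torsion-free sheaves is the sum of their
maximal slopes. It applies over $k$, because the maximal destabilizing
subsheaf is Galois invariant.

For a subspace $U\subseteq\Omega$, let $U_Y$ be the saturated subsheaf of
$\Omega_Y$ with generic fibre $U$. Put $\deg_YU=\deg\dv_Y\omega$, where
$\omega$ generates $\det U$. This is the degree of $U_Y$, and it does not
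decrease when $Y$ is blown up. Let $\hdeg U=\sup_Y\deg_YU$. We have
\begin{equation}\label{super}
\hdeg(U\cap U')+\hdeg(U+U')\geq\hdeg U+\hdeg U',
\end{equation}
since this holds on each model. By Lemma \ref{height}(a), $\hdeg\Omega$ is
finite. Every subspace has a complement spanned by part of a fixed basis of
$\Omega$, so \eqref{super} shows that $M=\sup_U\hdeg U$ is finite. The zero
subspace gives $M\geq0$.

Let $q$ be the largest dimension in which the supremum of $\hdeg$ is $M$.
There is $\eta>0$ such that all subspaces of larger dimension have
$\hdeg\leq M-\eta$. By \eqref{super}, two subspaces of dimension $q$ with
$\hdeg>M-\eta/2$ coincide. So $M$ is attained by a subspace of dimension $q$,
which we call $U$ from now on. Let $\cQ_Y=\Omega_Y/U_Y$ and $e=d-q$. On all
sufficiently high models $\deg_YU>M-\eta/2$. Every nonzero subsheaf of $\cQ_Y$
then has degree at most $-\eta/2$. So, if $e>0$, there is $c>0$ with
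\begin{equation}\label{slope}
\mu_{\max}(\cQ_Y)\leq-c\quad\text{on all sufficiently high models.}
\end{equation}

\begin{lem}\label{fol}
One has $dU\subseteq U\wedge\Omega$ and $\partial U\subseteq U$.
\end{lem}

\begin{proof}
We may assume $e>0$. Exterior differentiation induces a linear map
$U_Y\rightarrow(\bigwedge^2\cQ_Y)^{**}$. Its kernel has degree at most $M$, so
its image has degree at least $\deg_YU-M$, which is close to $0$ on high
models. By \eqref{slope}, a nonzero image would have slope at most $-2c$.
Hence the map is zero.

The map $U\rightarrow\Omega/U$ induced by $\partial$ is $K$-linear. Let $U_1$
be its kernel, and $U_2=U+\partial U$. Take a generator $\omega_1$ of
$\det U_1$ and a basis $\theta_1,\ldots,\theta_j$ of $U$ modulo $U_1$. Then
$$\omega=\omega_1\wedge\theta_1\wedge\ldots\wedge\theta_j,\qquad
\omega_2=\omega\wedge\partial\theta_1\wedge\ldots\wedge\partial\theta_j$$
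generate $\det U$ and $\det U_2$. Fix $Y$, and cover it by finitely many open
sets with \'etale coordinates. Choose $Y'$ over $Y$ on which the derivatives
$\partial g$ of all these coordinates define morphisms to $\PP^1$.

Let $w$ be stable, and let $\Lambda\subseteq\Lambda'$ be the lattices
generated over its ring by the forms regular at its centre on $Y$ and on $Y'$.
Then $\partial\Lambda\subseteq\Lambda'$. Denote by $w_Y$ and $w_{Y'}$ the
least value of the coordinates of a multivector in these lattices. The
quantity
$$w_{Y'}(\omega_2)+w_Y(\omega_1)-2w_Y(\omega)$$
does not depend on the choice of $\omega_1$ and the $\theta_i$. Choosing them
from a basis of $\Lambda$ adapted to $U_1\subseteq U$, we see that it is
nonnegative.

Pass to a model $Y''$ on which the three ideals of coordinates are invertible.
The quantity becomes $w(D_2+D_1-2D)$, for divisors independent of $w$. Here
$D_i\leq\dv_{Y''}\omega_i$, and $D$ is at least the pull-back of
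$\dv_Y\omega$. By \eqref{positive}, $\hdeg U_2+\hdeg U_1\geq2\deg_YU$. As $Y$
is arbitrary, $\hdeg U_2\geq M$. Hence $U_2=U$.
\end{proof}

The annihilator $\cG$ of $U$ is therefore a Lie algebra of derivations of $K$,
of dimension $e$ over $K$, and its field of constants
$K_0=\{g\in K:dg\in U\}$ is stable under $\partial$.

Let $g_0=1$, $g_1=y$, $g_2,\ldots,g_p$ generate $K$ over $k$. For $j\geq0$ put
$$K^{(j)}=K((t_1))\cdots((t_j)),\qquad H_j=K_0((t_1))\cdots((t_j)),$$
and let $\tau_i$ be the Taylor homomorphism in the variable $t_i$. The algebra
$\cG$ acts on $K^{(j)}$ through the coefficients, with field of constants
$H_j$.

\begin{lem}\label{wronski}
There is a constant $C$, independent of $j$, with the following property. Let
$s=s_0+\ldots+s_j$. The products $m_0\,\tau_1(m_1)\cdots\tau_j(m_j)$, where
$m_i$ is a monomial of degree $s_i$ in $g_0,\ldots,g_p$, span a space of
dimension at most $C(s+1)^e$ over $H_j$.
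\end{lem}

\begin{proof}
If $e=0$, then $K_0=K$ and there is nothing to prove. Let
$\phi=(\phi_1,\ldots,\phi_N)$ be such products, independent over $H_j$. The
vectors $\mathcal D\phi$, where $\mathcal D$ is a differential operator along
$\cG$, span $(K^{(j)})^N$: a linear relation between their coordinates with
minimal support, normalized to have a coefficient $1$, would have constant
coefficients. Let $N_0+\ldots+N_i$ be the dimension spanned by the operators
of order at most $i$. It is at most $(i+1)^e$.

Take $N$ operators $\mathcal D_a$, of which $N_i$ have order $i$. The Wronskian
$\det(\mathcal D_a\phi_b)$ depends only on their symbols. It thus defines a
nonzero power series $\cW$ in $t_1,\ldots,t_j$, with coefficients in
$$\mathcal E=\bigotimes_i\bigwedge\nolimits^{N_i}
\operatorname{Sym}^i(\Omega/U).$$
Multiplying $\phi$ by a scalar $g\in K^{(j)}$ multiplies $\cW$ by $g^N$. Let
$W\in\mathcal E$ be the first nonzero coefficient of $\cW$ for a graded
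monomial order, and $a_0$ the total degree at which it occurs.

Choose a model $Y$ on which \eqref{slope} holds and all the functions
$\partial^a(g_i/g_l)$, $a\leq a_0$, define morphisms to $\PP^1$. The $g_i$
generate a sheaf $\cO_Y(D_0)$, and $\deg D_0$ does not depend on $Y$. Consider
$W$ as a rational section of the reflexive sheaf obtained from $\mathcal E$ by
replacing $\Omega/U$ with $\cQ_Y$.

Let $Z$ be a prime divisor of $Y$. If $Z$ contains the centre of no stable
valuation, then $\deg Z=0$, by \eqref{positive} applied to $\pm Z$. Suppose
that $Z$ contains the centre of a stable valuation $w$, and choose $l$ with
$w(g_l)$ minimal. The functions $\partial^a(g_i/g_l)$, $a\leq a_0$, lie in the
ring of $w$. So they are regular at its centre, hence generically along $Z$.
In particular $\ord_Zg_l=-\ord_ZD_0$. Divide $\phi$ by
$g_l^{s_0}\prod\tau_i(g_l)^{s_i}$. Its coefficients of degree at most $a_0$
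become regular along $Z$, and $W$ is replaced by $W/g_l^{Ns}$. Evaluating on
operators built from vector fields of $\cG$ regular along $Z$, we obtain
$\ord_ZW\geq-Ns\ord_ZD_0$.

The divisor of $W$ thus has degree at least $-Ns\deg D_0$. By \eqref{slope}
and the theorem on tensor products, its degree is at most $-c\sum iN_i$. Hence
$\sum iN_i\leq C_1Ns$, with $C_1=\deg D_0/c$. At least half of the $N$
operators then have order at most $2C_1s$, and $N\leq2(2C_1s+1)^e$.
\end{proof}

\begin{lem}\label{flow}
The valuation $v$ is trivial on $K_0$, and $\tau(y)\in K\cdot K_0((t))$.
\end{lem}

\begin{proof}
Lemma \ref{wronski} with $j=0$ shows that the transcendence degree of $K/K_0$
is at most $e$. It is at least $e$, because $\cG$ kills $K_0$. So $U$ is
spanned by the differentials of a transcendence basis $\xi$ of $K_0/k$. If $v$
were nontrivial on $K_0$, it would be nontrivial on $k(\xi)$, and Lemma
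\ref{height}(b) would give $\hdeg U<0$. This is impossible, as $M\geq0$.

Suppose $\tau(y)\notin K\cdot K_0((t))$. We claim that $\tau_i(y)$ is not in
the field generated by $K$, $H_j$ and $\tau_{i+1}(y),\ldots,\tau_j(y)$.
Otherwise $B\tau_i(y)=A$, with $A$ and $B\neq0$ in the ring generated by these
elements. Take the coefficient of a monomial in the variables other than $t_i$
that occurs in $B$. The supports of elements of $H_j$ are well ordered, so the
coefficients of $A$ and $B$ are finite sums of products of an element of $K$
by an element of $K_0((t_i))$. This contradicts our supposition.

By the claim, the $2^j$ products of distinct elements $\tau_i(y)$ are
independent over $K\cdot H_j$. Also, $K$ and $H_j$ are linearly disjoint over
$K_0$, and the monomials of degree $s_0$ span a space of dimension at least
$s_0^e/e!$ over $K_0$. Lemma \ref{wronski}, with $s_1=\ldots=s_j=1$, gives
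$$2^js_0^e/e!\leq C(s_0+j+1)^e.$$
Letting $s_0\rightarrow\infty$, we get $2^j\leq Ce!$ for every $j$, which is
absurd.
\end{proof}

\subsection{Main result}

We can now answer Kolchin's question.

\begin{thm}\label{main}
Let $f\in\C[[x]]$ be differentially algebraic and not rational. For every
$\varepsilon>0$ there is a constant $C$ such that
$$\ord(Qf-P)\leq(1+\varepsilon)(\deg P+\deg Q)+C$$
for all nonzero $P,Q\in\C[x]$. In particular, for every $\varepsilon>0$,
$$\ord(f-P/Q)\leq(2+\varepsilon)\max(\deg P,\deg Q)+O_{f,\varepsilon}(1).$$
\end{thm}

We argue by contradiction. Suppose that there are pairs $(P_n,Q_n)$ with
\begin{equation}\label{toogood}
N_n=\ord(Q_nf-P_n)\geq(1+\varepsilon)h_n+n,\qquad h_n=\deg P_n+\deg Q_n.
\end{equation}
Removing a common factor preserves \eqref{toogood}. So we may take $P_n$ and
$Q_n$ coprime, and then $Q_n(0)\neq0$. We have $h_n\rightarrow\infty$. Indeed,
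along a subsequence with $h_n$ bounded, the fractions $P_n/Q_n$ would
eventually coincide, and would equal $f$.

The coefficients of $f$ lie in a finitely generated field $E$, since from some
index on they are given by Hurwitz's recursion (see \cite{DL}). We take $E$
large enough to define an equation for $f$. The condition $\ord(Qf-P)\geq N_n$
on polynomials of degrees at most $\deg P_n$ and $\deg Q_n$ is a linear system
over $E$. As $N_n>h_n$, all its nonzero solutions give the same fraction. So
we may assume $P_n,Q_n\in E[x]$.

We use the notation of Section 2, with $y=(P_n/Q_n)$ and $F=k(f,f',\ldots)$.
Note that $y-f\in\fm$. We do not yet assume that $y$ is differentially
algebraic.

\begin{lem}\label{aux}
Let $0<\delta<1$. There are $m\geq1$ and a differential polynomial $G(P,Q)$
over $k$, homogeneous of degree $m$ in each of $P$ and $Q$, such that:

\textup{(i)} every monomial of $G(fQ+R,Q)$ has degree at least $(1-\delta)m$
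in the indeterminate $R$ and its derivatives;

\textup{(ii)} for almost all $n$, one has $G(A_nP_n,A_nQ_n)\neq0$ for some
polynomial $A_n$ whose degree is bounded independently of $n$.
\end{lem}

\begin{proof}
\textit{First case: $y$ is differentially transcendental over $k$.} We count
dimensions as in Roth's construction, with derivatives as the variables. A
similar use of derivatives is made for list decoding in \cite{BCPZZ}. Take $G$
of order at most $m$. It has $\binom{2m}m^2$ unknown coefficients in $k$. The
number of monomials of degree $m-i$ in $R$ and $m+i$ in $Q$ is
$$\binom{2m-i}m\binom{2m+i}m=\binom{2m}m^2\,\prod_{l=1}^m
\Big(1-\frac{i^2}{(m+l)^2}\Big).$$
Condition (i) concerns the indices $\delta m<i\leq m$. So it amounts to at
most $m(1-\delta^2/4)^m\binom{2m}m^2$ linear equations, whose coefficients are
polynomials of degree at most $m$ in $f,\ldots,f^{(m)}$.

By inverting the separant of a minimal equation, we place $f$ in a finitely
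generated $k$-algebra stable under $\partial$. There, each derivation raises
the degree in the generators by a bounded amount. The coefficients of our
equations thus have degree $O(m^2)$, and span a $k$-space of dimension
$m^{O(1)}$. For large $m$ there are fewer equations over $k$ than unknowns,
and a nonzero $G$ satisfies (i).

Since $y$ is differentially transcendental, $G(yZ,Z)$ is a nonzero
differential polynomial in $Z$. For almost all $n$, so is $G(y_nZ,Z)$. With
$\deg A_n\leq m$, we can give $Z=A_nQ_n$ an arbitrary jet of order $m$ at a
general point. This proves (ii).

\textit{Second case: $y$ is differentially algebraic over $k$.} Let $K_0$ be
as in Lemma \ref{flow}, and $H=K_0((t))$. We have $B\tau(y)=A$, with $B\neq0$,
where the coefficients of the series $A,B\in K((t))$ lie in a
finite-dimensional $K_0$-space. As $v$ is trivial on $K_0$, it takes finitely
many values on this space. Divide $A$ and $B$ by a coefficient of $B$ of least
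value. All coefficients are now in $\cO$, since those of $\tau(y)$ are.
Reducing modulo $\fm$, we get in $\kappa((t))$
\begin{equation}\label{rational}
\bar B\,\tau(f)=\bar A,\qquad\bar B\neq0,
\end{equation}
where $\bar A,\bar B$ are $\kappa$-linear combinations of finitely many
elements $a_i\in H$.

We now form a Wronskian of the kind used in \cite{CC}, \cite{Os} and
\cite{St}. Let $V_s$ be the $K_0$-span of the monomials of degree at most $s$
in the $a_i$. Its dimension grows at most polynomially, so we can choose $s$
with $\dim V_s\geq(1-\delta)m$, where $m=\dim V_{s+1}$. Let $b_1,\ldots,b_m$ be
a basis of $V_{s+1}$. Consider the Wronskian with respect to $d/dt$,
$$\cW(P,Q)=W(b_1P,\ldots,b_mP,\,b_1Q,\ldots,b_mQ).$$
It is a differential polynomial over $H$, of degree $m$ in each of $P$ and
$Q$. Substitute $P=\tau(f)Q+R$. For $b\in V_s$, the elements $\bar Ab$ and
$\bar Bb$ lie in $\kappa V_{s+1}$, and by \eqref{rational}
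$$\bar Bb\,P-\bar Ab\,Q=\bar Bb\,R.$$
Since $\kappa$ and $H$ are linearly disjoint over $K_0$, column operations
over the field of constants $\kappa$ make $\dim V_s$ of the columns linear in
$R$. So every monomial of $\cW(\tau(f)Q+R,Q)$ has degree at least
$(1-\delta)m$ in $R$.

The field $\tau(k)=E(x+t)$ lies in $H$. Write $\cW=\sum_j\chi_j\,\tau(G_j)$,
where the $\chi_j\in H$ are independent over $\tau(k)$, the $G_j$ are
differential polynomials over $k$ of the same degrees as $\cW$, and $\tau$
acts on their coefficients. Elements of $F$ independent over $k$ are
independent over $K_0$ in $\kappa$, by Lemma \ref{indep}. Looking at the
lowest terms in $t$, we see that their images under $\tau$ are independent
over $H$. So $\tau(F)$ and $H$ are linearly disjoint over $\tau(k)$, and the
$\chi_j$ remain independent over $\tau(F)$. Hence every $G_j$ satisfies (i).

Suppose that all the $G_j$ vanish at $(P_n,Q_n)$. Then
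$\cW(\tau P_n,\tau Q_n)=0$, so $y_n(x+t)=b'/b$ with nonzero $b,b'\in V_{s+1}$.
In a fixed basis of the $K_0(t)$-span of $V_{s+1}$, the coordinates of $b$ and
$b'$ are rational functions of $t$ of bounded degree. This bounds $\deg y_n$,
whereas $\deg y_n\geq h_n/2$. So one of the $G_j$ satisfies (ii), with
$A_n=1$.
\end{proof}

Choose $\delta$ with $(1-\delta)(1+\varepsilon)>1$, and clear the denominators
of $G$. For almost all $n$, the polynomial $G(A_nP_n,A_nQ_n)$ is nonzero, of
degree at most $mh_n+O(1)$. Apply (i) with $Q=A_nQ_n$ and
$R=A_n(P_n-fQ_n)$. This polynomial vanishes at $x=0$ to order at least
$(1-\delta)mN_n-O(1)$. Therefore $(1-\delta)N_n\leq h_n+O(1)$, which
contradicts \eqref{toogood}. Theorem \ref{main} is proved.

\begin{rk}
The coefficient $1+\varepsilon$ is optimal, by the linear algebra recalled in
the introduction. It cannot be replaced by $1$: Jacobi's series $\sum x^{j^2}$
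is differentially algebraic, and its truncation of degree $j^2$ leaves a
remainder of order $j^2+2j+1$. The proof gives no bound for $C$.
\end{rk}

\subsection{Series with gaps}

We finally return to the case $Q=1$.

\begin{thm}
Let $f=\sum_{j\geq1}a_jx^{n_j}$, with $n_1<n_2<\ldots$ and all $a_j\neq0$. If
$f$ is differentially algebraic, then $n_{j+1}/n_j\rightarrow1$.
\end{thm}

\begin{proof}
If $f$ is rational, its coefficients satisfy a linear recurrence, and the gaps
$n_{j+1}-n_j$ are bounded. Otherwise apply Theorem \ref{main} with $Q=1$ and
$P$ the truncation of $f$ of degree $n_j$. This gives
$n_{j+1}\leq(1+\varepsilon)n_j+C$.
\end{proof}

Thus, for any $\lambda>1$, a series that is not a polynomial and whose
coefficients vanish on infinitely many intervals $(n,\lambda n)$ satisfies no
algebraic differential equation, whatever its other coefficients are.

\begin{thebibliography}{99}

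\bibitem{BDHS} I. Ben Yaacov, P. Destic, E. Hrushovski, M. Szachniewicz,
\textit{Globally valued fields: foundations}, arXiv:2409.04570.

\bibitem{BM} F. Bogomolov, M. McQuillan, \textit{Rational curves on foliated
varieties}, in Foliation Theory in Algebraic Geometry, Springer, 2016.

\bibitem{BCPZZ} J. Brakensiek, Y. Chen, A. Putterman, Z. Zhang, K. Z. Zheng,
\textit{Algorithmic list decoding of Reed--Solomon codes up to capacity},
arXiv:2609.08005.

\bibitem{CDT} F. Calegari, V. Dimitrov, Y. Tang, \textit{The linear
independence of $1$, $\zeta(2)$, and $L(2,\chi_{-3})$}, arXiv:2408.15403.

\bibitem{CP} F. Campana, M. P\u aun, \textit{Foliations with positive slopes
and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES
129 (2019).

\bibitem{CC} D. V. Chudnovsky, G. V. Chudnovsky, \textit{Rational
approximations to solutions of linear differential equations}, Proc. Nat.
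Acad. Sci. USA 80 (1983).

\bibitem{DL} J. Denef, L. Lipshitz, \textit{Power series solutions of
algebraic differential equations}, Math. Ann. 267 (1984).

\bibitem{GKP} D. Greb, S. Kebekus, T. Peternell, \textit{Movable curves and
semistable sheaves}, Int. Math. Res. Not. (2016); arXiv:1408.4308.

\bibitem{GS} D. Grigoriev, M. Singer, \textit{Solving ordinary differential
equations in terms of series with real exponents}, Trans. Amer. Math. Soc. 327
(1991).

\bibitem{Ka} I. Kaplansky, \textit{Maximal fields with valuations}, Duke Math.
J. 9 (1942).

\bibitem{KK} H. Knaf, F.-V. Kuhlmann, \textit{Abhyankar places admit local
uniformization in any characteristic}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005).

\bibitem{Ko} E. R. Kolchin, \textit{Rational approximation to solutions of
algebraic differential equations}, Proc. Amer. Math. Soc. 10 (1959), 238--244.

\bibitem{LR} L. Lipshitz, L. Rubel, \textit{A gap theorem for power series
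solutions of algebraic differential equations}, Amer. J. Math. 108 (1986).

\bibitem{OAI} OpenAI, \textit{Vojta's conjecture and strong Bombieri--Lang},
preprint, December 11, 2026.

\bibitem{Os} C. F. Osgood, \textit{Sometimes effective
Thue--Siegel--Roth--Schmidt--Nevanlinna bounds, or better}, J. Number Theory
21 (1985).

\bibitem{Pe} X. Peng, \textit{The truncated Vojta inequality over function
fields}, preprint, hexagon:2612.02436 (2026).

\bibitem{PS} M. van der Put, M. Singer, \textit{Galois Theory of Linear
Differential Equations}, Springer, 2003.

\bibitem{RG} M. Raynaud, L. Gruson, \textit{Crit\`eres de platitude et de
projectivit\'e}, Invent. Math. 13 (1971).

\bibitem{St} N. Steinmetz, \textit{Eine Verallgemeinerung des zweiten
Nevanlinnaschen Hauptsatzes}, J. Reine Angew. Math. 368 (1986).

\bibitem{Vo} P. Vojta, \textit{A more general abc conjecture}, Int. Math. Res.
Not. (1998), no. 21, 1103--1116.

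\end{thebibliography}

\end{document}
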